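# Big Ramsey degrees of hypergraphs with forbidden substructures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a countable homogeneous $r$-uniform hypergraph with free amalgamation has finite big Ramsey degrees if and only if it is the generic hypergraph or a generic clique-free hypergraph. In those cases it admits a big Ramsey structure. In particular, the generic tetrahedron-free hypergraph has finite degrees and the generic $K_4^-$-free hypergraph does not. The latter answers a question of Hubička and Konečný. We also classify the finitely constrained monotone free amalgamation classes with finite big Ramsey degrees, in all arities. As a special case we confirm a conjecture of Aranda et al.

## 1. Introduction

The *big Ramsey degree* of a finite structure $A$ in a countable structure $K$ is the least $d$ such that every finite colouring of the embeddings $A\to K$ takes at most $d$ values inside some copy of $K$. It is infinite if no such $d$ exists. A *big Ramsey structure* [15] is an expansion of $K$ with the following property: for each finite $A$, the number of expansions of $A$ induced by embeddings $A\to K$ is finite and equals the degree of $A$, and all these expansions occur in every copy of $K$.

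### Conventions

Languages are relational, with finitely many symbols of each positive arity. Relations hold only on tuples of distinct vertices. An *atom* is an expression $R(\bar v)$ with distinct entries, and its *support* is its set of entries. The *facts* of a structure are its true atoms. We write $D[S]$ for an induced substructure and identify $n$ with $\{0,\dots,n-1\}$.

A structure is *irreducible* if any two distinct vertices lie in a common fact. The *free amalgam* of two structures that agree on their intersection is their union, with no further facts. A *free amalgamation class* $\mathcal K$ is a hereditary class of finite structures that has a nonempty member and is closed under isomorphisms and free amalgams.

We use two standard properties of such a class and its Fraïssé limit $K$. A finite structure belongs to $\mathcal K$ if all its irreducible substructures do. If $D\in\mathcal K$, then every embedding of a substructure of $D$ into $K$ extends to $D$, with the new vertices outside any prescribed finite set.

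### Previous results

For binary languages the theory is well understood. Extending Dobrinen's theorem on Henson graphs [8], Zucker [16] proved that finitely constrained binary free amalgamation classes have finite big Ramsey degrees. Balko et al. [3] found their big Ramsey structures.

In higher arity, finiteness was proved for the generic 3-uniform hypergraph in [4]. Braunfeld et al. [5] extended this to unrestricted structures, and allowed forbidden structures whose vertices all lie in one fact. For genuine constraints such as the tetrahedron, there are results on vertex colourings [7]. Aranda et al. [1] announced a Ramsey theorem for a restricted kind of embeddings under a hypothesis called type-respecting amalgamation. They derived ordinary big Ramsey degrees from it in the binary case.

Recently Hu [9] constructed big Ramsey structures for unrestricted structures. Hu also gave a finitely constrained free amalgamation class with infinite degrees, in a specially designed language of seventeen symbols. That work does not treat hypergraphs with forbidden substructures.

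Let $K_4^-$ be the 3-uniform hypergraph with four vertices and three edges. Hubička and Konečný [11, Question 8.20] ask whether the generic $K_4^-$-free hypergraph has finite big Ramsey degrees. They list this as one of two problems that are "probably the most striking" on the way to an infinitary Nešetřil–Rödl theorem.

### New results

**Theorem 1.1.** Let $r\ge2$, and let $K$ be the Fraïssé limit of a free amalgamation class $\mathcal K$ of $r$-uniform hypergraphs. The following are equivalent.

1. $K$ has finite big Ramsey degrees.
2. $K$ admits a big Ramsey structure.
3. $\mathcal K$ consists of all finite $r$-uniform hypergraphs, or of all those omitting the complete hypergraph $K_n^{(r)}$ for some $n\ge r$.

The class is not assumed to be finitely constrained. The answer to Question 8.20 is negative, whether $K_4^-$ is forbidden as an induced or as an arbitrary subhypergraph. In both cases our proof shows that the edgeless hypergraph on six vertices has infinite degree.

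The positive half is a case of a more general theorem. A *pattern* is a finite nonempty set of variables together with a set of literals (atoms or negated atoms) on them. It is *realised* in a structure if some injective assignment makes all its literals true. A set of variables is *covered* if it has at most one element or lies in the support of a positive literal. A pattern is *clique-like* if:

- **(P1)** every pair of variables is covered;
- **(P2)** $(e\setminus\{a\})\cup\{b\}$ is covered whenever $e$ is the support of a literal, $a\in e$, and $b$ is any variable.

**Theorem 1.2.** Let $\mathcal K$ be the class of finite structures realising no member of a given finite set of clique-like patterns, and suppose $\mathcal K$ has a nonempty member. Then $\mathcal K$ is a free amalgamation class, and its limit has finite big Ramsey degrees and admits a big Ramsey structure.

For example, suppose all arities are at most $r$, where $r\ge2$. The theorem applies when we forbid induced copies of finitely many structures in which every set of between $2$ and $r$ vertices lies in a fact. The case $r=2$ recovers the finiteness and existence theorems of [16, 3]. The empty set of patterns recovers [9, Corollary 1.2].

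A class is *monotone* if it is closed under deleting facts. Its *bounds* are the non-members that are minimal under deleting vertices and facts. For monotone classes our condition is exact.

**Theorem 1.3.** Let $K$ be the limit of a monotone free amalgamation class with finitely many bounds. The following are equivalent.

1. $K$ has finite big Ramsey degrees.
2. $K$ admits a big Ramsey structure.
3. The facts of each bound form a clique-like pattern.

Aranda et al. [1, Problem 1.4] conjectured that finiteness fails for the single bound with facts $E(1,0),E(1,2),E(1,3),H(0,2,3)$. Here $\{1,2,3\}$ is not covered, so (P2) fails and Theorem 1.3 confirms their conjecture.

We do not compute exact degrees, and we do not classify non-monotone classes in arbitrary languages.

### Methods

The proof of Theorem 1.2 builds on two ideas of Hu [9]. The first is a single marker construction, with a cutoff depending on position, that bounds the envelopes of finite sets of all sizes at once. It refines the markers of [4, 5]. The second is a recurrence argument, extending [13], that turns such uniform bounds into a big Ramsey structure.

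To accommodate forbidden structures, we replace valuation trees by words whose letters are rules for adding a vertex. Parameter words entered the subject in [10], and duplication of levels is central to [2]. Lemma 6.1 is a form of the type-respecting amalgamation of [1].

The lower bound counts the steps of an iteration, as does the colouring for infinitely many edge labels in [12]. A probabilistic argument gives us control of this iteration inside an arbitrary copy.

## 2. Blockers and the classification theorems

**Definition 2.1.** A *blocker* in $\mathcal K$ consists of a finite set $Y$, a subset $X\subseteq Y$ with $|X|\ge2$, two further vertices $a,b$, a structure $B\in\mathcal K$ on $Y\cup\{a,b\}$, and a structure $C\in\mathcal K$ on $Y\cup\{a\}$, such that:

- **(B1)** $C$ and $B-b$ agree on every atom whose support does not contain $X\cup\{a\}$;
- **(B2)** no member of $\mathcal K$ on $Y\cup\{a,b\}$ both induces $C$ and agrees with $B$ on every atom whose support does not contain $X$.

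**Theorem 2.2.** Suppose a free amalgamation class with limit $K$ has a blocker. Let $A$ be the free amalgam of three copies of $B-b$ over $Y$. There is a colouring of the embeddings $A\to K$ by natural numbers that takes every positive value in every copy of $K$. In particular, $A$ has infinite big Ramsey degree.

We first deduce the classifications from Theorems 1.2 and 2.2. In both, (2) implies (1) by definition.

*Proof of Theorem 1.1.* Symmetry of the edge relation is enforced by forbidding the patterns $R(\bar x)\wedge\neg R(\bar x')$, where $\bar x'$ is a permutation of $\bar x$. These are clique-like, as is the pattern of facts of $K_n^{(r)}$. Hence (3) implies (2).

Suppose (3) fails. Then some non-member of $\mathcal K$ that is minimal under deleting vertices is not complete. Among these choose $F$ with the fewest edges. It is irreducible, so $r\ge3$ and $F$ has both an edge and a non-edge. Passing from one to the other a vertex at a time, we find an $(r-1)$-set $X$ and vertices $a,b\notin X$ such that $X\cup\{a\}$ is an edge and $X\cup\{b\}$ is not.

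Let $F_0$ be $F$ with the edge $X\cup\{a\}$ deleted. We claim that $F_0\in\mathcal K$. Otherwise $F_0$ contains a minimal non-member, which is complete by the choice of $F$. That complete hypergraph is then a proper induced subhypergraph of $F$, which is impossible.

Let $F'$ and $F_0'$ be the images of $F$ and $F_0$ under a renaming that fixes $X$, sends $a$ to $b$, and sends all other vertices to new ones. Let $B$ be the free amalgam of $F_0$ and $F_0'$ over $X\cup\{b\}$, which is a non-edge in both. Let $C$ be the free amalgam of $F-b$ and $F'-b$ over $X$. Both belong to $\mathcal K$. Let $Y$ consist of the vertices other than $a,b$.

The structure $C$ is $B-b$ with the edge $X\cup\{a\}$ added, so (B1) holds. A hypergraph as in (B2) is determined except on $X\cup\{b\}$. If this set is a non-edge, the hypergraph contains an induced $F$. If it is an edge, the hypergraph contains an induced $F'$. So (B2) holds, and (1) fails by Theorem 2.2. ∎

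*Proof of Theorem 1.3.* The class consists of the structures that realise no bound's pattern of facts. Hence (3) implies (2).

Bounds are irreducible, so they satisfy (P1). If (3) fails, some bound $F$ has a fact $\alpha$ with support $X\cup\{a\}$, where $a\notin X$, and a vertex $b$ such that $X\cup\{b\}$ is not covered. Necessarily $b\notin X\cup\{a\}$ and $|X|\ge2$.

Let $B$ be $F$ with $\alpha$ deleted, and let $C=F-b$. Both are in the class, and (B1) holds. No fact of $F$ contains $X\cup\{b\}$, so a structure as in (B2) would have every fact of $F$. Thus (B2) holds, and (1) fails. ∎

## 3. Proof of Theorem 2.2

A *cylinder intersection* in $M^X$ is a set $\bigcap_{x\in X}Z_x$, where membership in $Z_x$ does not depend on coordinate $x$.

**Lemma 3.1.** For $0<\varepsilon<1$ there are an integer $M\ge 1$ and a set $\Lambda\subseteq M^X$ of density at most $\varepsilon$ that meets every cylinder intersection of density at least $\varepsilon$.

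*Proof.* Put $k=|X|$, and include each point in $\Lambda$ independently with probability $\varepsilon/2$. By Markov's inequality, the density exceeds $\varepsilon$ with probability at most $1/2$. There are at most $2^{kM^{k-1}}$ cylinder intersections. Each one of density at least $\varepsilon$ is missed with probability at most $\exp(-\varepsilon^2M^k/2)$. For large $M$ the total failure probability is less than $1$. ∎

### The colouring

Let $K$ have vertex set $\omega$, and let $f:B[Y]\to K$ be an embedding. Say that $v'$ *blocks* $v$ over $f$ if the map $f\cup\{a\mapsto v,\ b\mapsto v'\}$ is injective and preserves the truth value of every atom of $B$ whose support does not contain $X$. Let $\pi_f(v)$ be the least such $v'$, or $\infty$ if there is none. For $u,t\in\omega$ put
$$T_{f,u}(t)=\max\big(\{t\}\cup\{\pi_f(v):v\le t,\ \pi_f(v)<u\}\big).$$
This is nondecreasing in $t$.

Write an embedding of $A$ as $(f,s,s',u)$, where $s,s',u$ are the images of the three copies of $a$. Its colour is the least $j$ such that the $j$-th iterate satisfies $T_{f,u}^{\,j}(s)\ge s'$. If there is no such $j$, its colour is $0$.

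Fix a copy $K'\subseteq K$ of $K$. Note that $\pi_f$ is always computed in $K$.

### Long chains in $K'$

We choose vertices $a_0<a_1<\cdots$ and $b_{i,\sigma}$ of $K'$ as follows. Start with $a_0<a_1$. Once $a_{i+1}$ is chosen, apply Lemma 3.1 with
$$\varepsilon_i=\frac{2^{-i-2}}{a_{i+1}+2}$$
to obtain $M_i$ and $\Lambda_i$. Choose a new vertex $b_{i,\sigma}$ for each $\sigma\in M_i^X\setminus\Lambda_i$. Then choose $a_{i+2}$ above all vertices chosen so far.

We require each pair $(a_i,b_{i,\sigma})$ to induce a copy of $B[\{a,b\}]$, with no other facts among the chosen vertices. Free amalgamation and the extension property make this possible.

**Lemma 3.2.** For every $n\ge1$ there is an embedding $f:B[Y]\to K'$ such that $f$ and $a_0,\dots,a_{n-1}$ form a free amalgam of $n$ copies of $B-b$ over $Y$, and
$$a_{i+1}<\pi_f(a_i)<a_{i+2}\qquad(i<n).$$

*Proof.* Put $\Xi=\prod_{i<n}M_i$. We build a structure $D$ whose vertices are the $a_i$ and $b_{i,\sigma}$ with $i<n$, the elements of $Y\setminus X$, and the elements of $X\times\Xi$. Each vertex has an evident *name* in $Y\cup\{a,b\}$.

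For $\xi\in\Xi^X$, let $f_\xi$ fix $Y\setminus X$ and send $x\in X$ to $(x,\xi(x))$. Define $\xi_i\in M_i^X$ by $\xi_i(x)=\xi(x)(i)$. For each $i<n$ and each $\xi$, place one *piece*:

- if $\xi_i\in\Lambda_i$, a copy of $C$ along $f_\xi\cup\{a\mapsto a_i\}$;
- otherwise, a copy of $B$ along $f_\xi\cup\{a\mapsto a_i,\ b\mapsto b_{i,\xi_i}\}$.

By (B1), two pieces could disagree only on an atom whose names include $X\cup\{a\}$. Such an atom determines $i$ and $\xi$, so it lies in only one piece. Let $D$ be the union of the pieces. Each piece is then an induced substructure.

Consider an irreducible substructure of $D$. Any two of its vertices lie in a common piece, so it has at most one vertex of each name. If it contains $b_{i,\sigma}$, then any vertex named $a$ in it is $a_i$, and each of its vertices $(x,\eta)$ satisfies $\eta(i)=\sigma(x)$. In all cases it lies in one piece. Thus $D\in\mathcal K$. By the extension property we may assume that $D\subseteq K'$, with the $a_i$ and $b_{i,\sigma}$ in their chosen places.

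Fix $i<n$ and any $v\in K$. Let $Z$ be the set of $\xi$ such that $v$ blocks $a_i$ over $f_\xi$. Each atom in the definition of blocking omits some $x\in X$, so its truth value does not depend on $\xi(x)$. Each inequality $v\ne f_\xi(y)$ also ignores some coordinate, since $|X|\ge2$.

Therefore, when all $\xi_j$ with $j\ne i$ are fixed, the resulting section of $Z$ is a cylinder intersection in $M_i^X$. By (B2) it misses $\Lambda_i$, so its density is less than $\varepsilon_i$. Hence $Z$ has density less than $\varepsilon_i$.

Choose $\xi$ uniformly at random. Summing over $v\le a_{i+1}$ gives
$$\Pr\big[\xi_i\in\Lambda_i\ \text{ or }\ \pi_{f_\xi}(a_i)\le a_{i+1}\big]\le(a_{i+1}+2)\varepsilon_i=2^{-i-2}.$$
So some $\xi$ avoids these events for all $i<n$. For this $\xi$ we have $\pi_{f_\xi}(a_i)\le b_{i,\xi_i}<a_{i+2}$, and $f=f_\xi$ is as required. ∎

### Every positive colour occurs

Let $f_n$ be given by Lemma 3.2. Pass to a subsequence along which, for every $v$, the value $\pi_{f_n}(v)$ either is eventually a fixed integer or tends to infinity. Call the limit $\pi(v)$, and put
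$$T(t)=\max\big(\{t\}\cup\{\pi(v):v\le t,\ \pi(v)<\infty\}\big).$$

Given $q\ge1$, choose $m$ with $a_m>T^q(a_0)$, and put $u=a_{m+1}$. Take $f=f_n$ from the subsequence, with $n\ge m+2$ so large that $\pi_f(v)=\pi(v)$ whenever $v<u$ and $\pi_f(v)<u$. Then $T_{f,u}(t)\le T(t)$ for $t<u$, and so
$$T_{f,u}^{\,q}(a_0)<a_m.$$

For $i<m$, let $d_i$ be the colour of the embedding $(f,a_i,a_m,u)$ of $A$ into $K'$. Lemma 3.2 gives $T_{f,u}(a_i)>a_{i+1}$ for all $i<m$. Hence the iteration from each $a_i$ reaches $a_m$, with $d_{m-1}=1$ and $d_i\le d_{i+1}+1$ for $i<m-1$. The displayed inequality gives $d_0>q$.

The sequence $d_{m-1},\dots,d_0$ starts at $1$, ends above $q$, and increases by at most one at each step. It therefore contains $1,\dots,q$. Since $q$ and $K'$ were arbitrary, every positive colour occurs in every copy. Truncating the colouring at $q$ shows that the degree of $A$ is at least $q$, for every $q$. ∎

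## 4. Parameter words

The rest of the paper proves Theorem 1.2. Its only Ramsey-theoretic input is the Carlson–Simpson lemma [6] for increasing alphabets. See [14, Theorem 2] for this formulation and a proof.

**Theorem 4.1.** Let $\Delta_0\subseteq\Delta_1\subseteq\cdots$ be nonempty finite alphabets with union $\Delta$. For every finite colouring of the finite words over $\Delta$, there are finite words $w_i(x)$ over $\Delta\cup\{x\}$, each containing $x$, such that:

- $w_i(x)$ begins with $x$ for $i\ge1$;
- all words $w_0(a_0)\cdots w_n(a_n)$ with $n\ge0$ and $a_i\in\Delta_i$ have the same colour.

We need a multidimensional version, which follows by a standard fusion. Fix nonempty finite alphabets $\Sigma_0\subseteq\Sigma_1\subseteq\cdots$. A *parameter word* is an infinite sequence $U$ with $U(j)\in\Sigma_j\cup\{\lambda_0,\lambda_1,\dots\}$, in which every $\lambda_i$ occurs and the first occurrences are in increasing order.

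The product $WU$ is obtained by replacing each $\lambda_i$ in $W$ by $U(i)$. This makes the parameter words a monoid. Let $U|k$ be the part of $U$ before the first $\lambda_k$. If it has length $\ell$, then $(WU)|k$ depends only on $W|\ell$ and $U|k$.

**Lemma 4.2.** For every $k$ and every finite colouring $\chi$ of the words $U|k$, there is a parameter word $W$ such that $\chi((WU)|k)$ does not depend on $U$.

*Proof.* Say that $U$ *fixes $m$* if it begins with $\lambda_0\cdots\lambda_{m-1}$. Such words are closed under products. We first prove the following.

$(*)$ For every finite colouring $c$ of the words $U|m$ with $U$ fixing $m$, there is $V$ fixing $m$ such that $c((VU)|m)$ is the same for all $U$ fixing $m$.

Put $\Delta_j=\Sigma_{m+j}\cup\{\lambda_0,\dots,\lambda_{m-1}\}$ and fix $a\in\Sigma_0$. For a word $s$ over $\bigcup_j\Delta_j$, let $\tilde s$ result from replacing each $s(j)\notin\Delta_j$ by $a$. Apply Theorem 4.1 to the colouring $s\mapsto c(\lambda_0\cdots\lambda_{m-1}\tilde s)$.

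Let $V$ be $\lambda_0\cdots\lambda_{m-1}$ followed by $w_0(a)w_1(\lambda_m)w_2(\lambda_{m+1})\cdots$, with the same replacement applied to the constant letters. Substituting a letter of $\Delta_j$ for $\lambda_{m+j}$ puts it only in positions where no replacement is needed. This proves $(*)$.

We now use induction on $k$. The case $k=0$ is $(*)$ with $m=0$. For $k\ge1$, list the words $U|(k-1)$ as $g_0,g_1,\dots$ in order of nondecreasing length. Put $m_i=|g_i|+1$, so that $m_i\to\infty$, and put $\hat g_i=g_i\lambda_{k-1}\lambda_k\cdots$.

Every $U$ with $U|(k-1)=g_i$ equals $U'\hat g_i$ for some $U'$ fixing $m_i$. Indeed, from position $m_i$ on, obtain $U'$ from $U$ by replacing each variable by $\lambda_p$, where $p$ is its first position in $\hat g_i$. Moreover, $(U'\hat g_i)|k$ depends only on $U'|m_i$.

Let $W_0$ be the identity. By $(*)$, choose $W_{i+1}=W_iV_i$, with $V_i$ fixing $m_i$, so that $\chi((W_{i+1}U'\hat g_i)|k)$ has one value $c(g_i)$ for all $U'$ fixing $m_i$. This remains true with any later $W_j$ in place of $W_{i+1}$, since all later $V_j$ fix $m_i$.

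For each $\ell$, the word $W_j|\ell$ is eventually constant. So the $W_j$ converge to a parameter word $W_\infty$, and
$$\chi((W_\infty U)|k)=c(U|(k-1))\quad\text{for all }U.$$
Take $W'$ for $c$ by induction. Then $W=W_\infty W'$ works. ∎

## 5. Rules and envelopes

Fix the patterns of Theorem 1.2, and let $N\ge1$ bound their numbers of variables. Enlarge the language by a new symbol $J_l$ of arity $l+1$ for each $l\ge1$. A countable structure in the enlarged language is *legal* if it realises none of the patterns.

By (P1), a realisation in a free amalgam lies in one of the two sides. So free amalgams of legal structures are legal, and $\mathcal K$ is a free amalgamation class. Let $K$ be its limit.

Fix a legal one-vertex structure. Adding a *blank vertex* means taking the disjoint union with it.

### Rules

An *$m$-structure* is a legal structure whose vertex set contains $m=\{0,\dots,m-1\}$, called the *base*. Its other vertices are *outer*, and we rename them freely.

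A *rule of length $m$* assigns to each $m$-structure $D$ a legal extension $y(D)$ by one vertex $*$. We require that every embedding $D\to D'$ fixing the base pointwise extends, by $*\mapsto *$, to an embedding $y(D)\to y(D')$.

The *outer part* of an atom is the set of outer vertices of $D$ in it. A rule has *width at most $w$* if every fact containing $*$ has an outer part of size at most $w$. Such a rule is determined by its values on structures with at most $w$ outer vertices. So there are finitely many rules of given length and width at most $w$. Let $\mathbf 0$ be the rule of length $0$ that adds a blank vertex.

The next lemma is our only use of (P2).

**Lemma 5.1.** Let $D$ be an $m$-structure. Let $\mathcal G$ be a nonempty family of sets of outer vertices that is closed under subsets. Let $D'$ extend $D$ by a vertex $*$, so that every fact containing $*$ has its outer part in $\mathcal G$.

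Then any realisation of a pattern in $D'$ uses $*$. Each of its literals that involves $*$ or a base vertex has its outer part in $\mathcal G$.

*Proof.* The realisation uses $*$ because $D$ is legal. Let $e$ be the support of a literal, containing a vertex $a$ that is $*$ or a base vertex. We may assume that its outer part $X$ is nonempty. By (P2), the set $(e\setminus\{a\})\cup\{*\}$ lies in a fact of $D'$. The outer part of that fact contains $X$, so $X\in\mathcal G$. ∎

### Markers

Enumerate $K$ as $o_0,o_1,\dots$, and call these vertices *originals*. No $J_l$ holds among them. Immediately before each $o_v$ we insert a finite *block* of new vertices, called *markers*. Each block is divided into *groups*, which are intervals of at most $N$ vertices.

The construction is by recursion on $v$. Let $I_v$ consist of $o_0,\dots,o_v$ and the blocks before $o_0,\dots,o_{v-1}$. Let $O_v=\{o_i:i>v\}$. The block before $o_v$ has the following groups.

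- For each nonempty $Q\subseteq I_v$ with $|Q|\le N$, there are $N$ groups $Q'$, each a *copy of $Q$ over $O_v$*. This means that a bijection $Q\to Q'$, together with the identity on $O_v$, is an isomorphism.
- For each $1\le l\le v$ and each atomic formula $\varphi(x_1,\dots,x_l)$ with distinct entries and parameters in $I_v$, there is a one-vertex group $\{b_\varphi\}$. It is a blank vertex, except that $J_l(b_\varphi,\bar x)$ holds exactly for those $\bar x$ from $O_v$ that satisfy $\varphi$.

No other facts are added. The cutoff $l\le v$, adapted from [9, Section 4], keeps each block finite. So we may identify the resulting ordered set with $\omega$. Call the structure $H$.

Each group is added by free amalgamation of a legal structure over $O_v$; for the second kind, recall that the $J_l$ do not occur in the patterns. Hence $H$ is legal. By construction:

**(H)** A fact containing a marker of the block before $o_v$ consists of members of that marker's group and vertices of $O_v$.

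**Proposition 5.2 (envelopes).** For every $k\ge1$ there is $w(k)$ with the following property. Every set $S$ of $k$ originals lies in a set $E\subseteq\omega$ with $|E|\le w(k)$ such that, for every $b<\max E$ with $b\notin E$, there is a rule $z$ of length $b$ satisfying
$$z(H[b\cup Y])=H[(b+1)\cup Y],\qquad Y=\{e\in E:e>b\}.$$
Here $*$ is identified with the vertex $b$.

*Proof.* Put $S'=S\cup\{o_0,\dots,o_{k-1}\}$, so that $\max S'=\max S$. Throughout, types are quantifier-free. Call $b<\max S$ *new* if some injective tuple of length at most $N$ from $[0,b]$ has a type over $\{s\in S':s>b\}$ that is not realised in $[0,b)$.

There are at most $2k$ possible parameter sets. The number of relevant types over each is bounded in terms of $k$, and each type accounts for at most one new vertex. Let $E$ consist of $S'$ and all groups containing a new marker. Its size is bounded in terms of $k$, and $\max E=\max S$.

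*No original is new.* Let $b=o_v$, and let $Q\subseteq[0,b]$ contain $b$, with $|Q|\le N$. Put $Q_1=Q\cap I_v$ and $Q_2=Q\setminus I_v$. Then $Q_2$ lies in the block before $o_v$ and $|Q_2|<N$. So one of the $N$ copies $Q_1'$ of $Q_1$ in that block misses $Q_2$. By (H), no fact meets both $Q_2$ and $Q_1\cup Q_1'$. Thus $Q_1'\cup Q_2\subseteq[0,b)$ has the same type over $O_v$ as $Q$.

Now fix $b<\max E$ outside $E$. It is not new. The markers in $Y$ form whole groups above $b$, so by (H) none of them lies in a fact with a vertex of $[0,b]$. Consequently:

**(a)** For every $Q\subseteq[0,b]$ with $|Q|\le N$, there is an injection $h:Q\to[0,b)$ such that $h\cup\mathrm{id}_Y$ is an isomorphism $H[Q\cup Y]\to H[h[Q]\cup Y]$.

We also claim:

**(b)** Injective tuples from $Y$ with the same type over $[0,b)$ have the same type over $[0,b]$.

Suppose not. After passing to subtuples, there are $\bar x,\bar x'$ of the same type over $[0,b)$ and an atomic formula $\varphi$ that holds of $\bar x$ and fails of $\bar x'$. Its parameters lie in $[0,b]$ and include $b$, and it uses every entry of $\bar x$.

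If $b$ is a marker, (H) puts all the parameters in its group, and (a) gives a contradiction. If $b=o_v$, then $v\ge k$ because $b\notin S'$. The tuple $\bar x$ contains no marker, so it lies in $S$ and has length $l\le k\le v$. By (H) the parameters lie in $I_v$. Hence the marker $b_\varphi<b$ exists, and $J_l(b_\varphi,\cdot)$ distinguishes $\bar x$ from $\bar x'$. This contradiction proves (b).

*The rule.* Let $D$ be a $b$-structure. Call a set $X$ of outer vertices *good* if some injection $\iota:X\to Y$, together with the identity on the base, embeds $D[b\cup X]$ into $H$. Subsets of good sets are good.

If the empty set is not good, let $z$ add a blank vertex. Otherwise, declare an atom containing $*$ true exactly when its outer part $X$ is good and its image under $\mathrm{id}\cup\iota\cup\{*\mapsto b\}$ is true in $H$. By (b), the choice of $\iota$ does not matter. The construction commutes with embeddings fixing the base, and it has the required value on $H[b\cup Y]$.

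It remains to show that $z(D)$ is legal when the empty set is good. Suppose it realises a pattern. Identify $*$ with $b$, let $Q$ be the set of non-outer vertices used, and take $h$ from (a).

By Lemma 5.1, every literal meeting $Q$ has a good outer part. We can therefore transport it to $H$ by $\iota$, apply $h$, and transport it back to $D$, without changing its truth value. The other literals are unaffected by $h$. So replacing $Q$ by $h[Q]$ realises the pattern in $D$, a contradiction. ∎

## 6. Proof of Theorem 1.2

### Evaluating words

Fix $w$, and let $\Sigma_j$ be the set of rules of length at most $j$ and width at most $w$. For a parameter word $U$, let $c_i$ and $p_i$ be the first positions of $\lambda_{2i}$ and $\lambda_{2i+1}$. Thus $c_0<p_0<c_1<p_1<\cdots$.

Given $u=U|2n$ and an $n$-structure $C$, we define a $c_n$-structure $u(C)$ with the same outer vertices. Start from $C$, with each base vertex $i$ renamed $p_i$. Go through $j=0,\dots,c_n-1$ in order. The *active* set $Z_j$ consists of the outer vertices and those $p_i$ with $i<n$ and $c_i>j$. If $j$ is some $p_i$, do nothing. Otherwise add the vertex $j$ as follows, with no further facts.

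- If $U(j)$ is a rule $y$ of length $m$, apply $y$ to the structure induced on $m\cup Z_j$, with $j$ as $*$.
- If $U(j)=\lambda_{2i}$, add $j$ as a blank vertex.
- If $U(j)=\lambda_{2i+1}$, so that $j>p_i$, make $j$ a copy of $p_i$ over $c_i\cup Z_j$.

Each step is a free amalgam of legal structures, so $u(C)$ is legal. The same procedure applied to all of $U$ and to $H$ gives a legal structure $G=U(H)$ on $\omega$, and $i\mapsto p_i$ embeds $H$ into $G$. We need three properties.

- **(E1)** An embedding $C\to C'$ fixing the base induces an embedding $u(C)\to u(C')$ fixing the base.
- **(E2)** For $u=U|2b$, we have $G[c_b\cup\{p_i:i\ge b\}]=u(H)$. Here $H$ is regarded as a $b$-structure, and its outer vertex $i$ is renamed $p_i$.
- **(E3)** No fact of $G[p_b\cup\{p_i:i\ge b\}]$ contains both $p_b$ and a vertex of $[c_b,p_b)$.

Property (E1) follows by induction on the steps. Property (E2) holds because every $p_i$ with $i\ge b$ is active at all steps before $c_b$. A fact violating (E3) would be created at a step $j\in[c_b,p_b)$. But $p_b$ is then greater than $j$ and inactive, so it lies in no fact created at that step.

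**Lemma 6.1.** Let $u=U|2b$, and let $z$ be a rule of length $b$. There is a rule $y$ of length $c_b$ and width at most $w$ such that
$$y(u(C))=u(z(C))$$
for every $b$-structure $C$ with at most $w$ outer vertices. On the right, $*$ is treated as an outer vertex of $z(C)$.

*Proof.* Given a $c_b$-structure $D$, let $C$ be the $b$-structure it induces on $p_0,\dots,p_{b-1}$ and the outer vertices, with $p_i$ renamed $i$. Then $D$ and $u(C)$ have the same vertices. Call a set $X$ of outer vertices *good* if $|X|\le w$ and $D$ and $u(C)$ agree on $c_b\cup X$.

If the empty set is not good, let $y$ add a blank vertex. Otherwise, declare an atom containing $*$ true exactly when its outer part is good and it is true in $u(z(C))$. By (E1), this commutes with embeddings fixing the base and gives the stated identity.

Suppose the empty set is good and $y(D)$ realises a pattern. By Lemma 5.1, each literal involving $*$ or the base has a good outer part, and so holds in $u(z(C))$. The remaining literals involve only outer vertices of $D$, where both structures agree with $C$. So the legal structure $u(z(C))$ realises the pattern, a contradiction. ∎

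### Canonical colourings

Let $K^{(k)}$ be the set of nonempty injective tuples from $K$ of length at most $k$. For each nonempty injective tuple $\bar a$, fix an envelope $E$ of its entries as in Proposition 5.2. Let $t(\bar a)$ record the structure $H[E]$, renumbered increasingly onto $|E|$, together with the positions of the entries of $\bar a$ in it. This one function $t$ takes finitely many values on each $K^{(k)}$.

**Proposition 6.2.** For every $k$ and every finite colouring $\chi$ of $K^{(k)}$, there is an embedding $g:K\to K$ such that $\chi(g\bar a)$ depends only on $t(\bar a)$.

*Proof.* Put $w=\max_{l\le k}w(l)$. For each legal structure $G$ on an initial segment of $\omega$, choose an embedding $\theta_G$ of its reduct to the original language into $K$. By the extension property and recursion on size, we can arrange that $\theta_{G[m]}$ is always the restriction of $\theta_G$.

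Let $\tau=(D;i_1,\dots,i_l)$ be a value of $t$ on $K^{(k)}$, with $|D|=n$. Colour the words $u=U|2n$ by
$$\chi_\tau(u)=\chi\big(\theta_{u(D)}(p_{i_1}),\dots,\theta_{u(D)}(p_{i_l})\big),$$
where the positions $p_i$ are those of $u$. Applying Lemma 4.2 finitely many times, we find $W$ such that each $\chi_\tau((WU)|2n)$ is independent of $U$.

Choose $\nu_0<\nu_1<\cdots$ so that $\nu_{2b+1}$ is at least the first position of $\lambda_{\nu_{2b}}$ in $W$. Let $V$ have $\lambda_i$ at position $\nu_i$ and $\mathbf 0$ elsewhere. Put $W'=WV$. From now on $c_b$ and $p_b$ refer to $W'$, so that
$$c_b\le\nu_{2b+1}.$$
Put $G=W'(H)$, and define $g(o)=\theta_G(p_o)$ for each original $o$. This is an embedding $K\to K$.

Fix $\bar a\in K^{(k)}$, with envelope $E=\{e_0<\dots<e_{n-1}\}$ and $t(\bar a)=\tau=(D;i_1,\dots,i_l)$. Put
$$\ell=e_{n-1}+1,\qquad P=\{p_e:e\in E\},\qquad P_b=\{p_e:e\in E,\ e>b\}.$$

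For $b\in\ell\setminus E$, take the rule from Proposition 5.2 and apply Lemma 6.1 with the word $W'|2b$. By (E1) and (E2), we obtain a rule $y_b$ of length $c_b$ and width at most $w$ such that
$$y_b(G[c_b\cup P_b])=G[c_b\cup\{p_b\}\cup P_b],\tag{1}$$
with $*$ identified with $p_b$. Since $c_b\le\nu_{2b+1}$, we have $y_b\in\Sigma_{\nu_{2b+1}}$.

We may therefore form a parameter word $U$ from $V$ by these simultaneous replacements:

- $\lambda_{2e_i},\lambda_{2e_i+1}$ become $\lambda_{2i},\lambda_{2i+1}$, for $i<n$;
- $\lambda_{2b},\lambda_{2b+1}$ become $\mathbf 0,y_b$, for $b\in\ell\setminus E$;
- $\lambda_{2\ell+i}$ becomes $\lambda_{2n+i}$, for $i\ge0$.

Then $u=(WU)|2n$ is $W'|2\ell$ with the same replacements. We claim that
$$u(D)=G[c_\ell].\tag{2}$$

We show by induction that, just before step $j$, the evaluation of $u$ on $D$ has produced $G[j\cup P]$. This holds for $j=0$. The active vertices at step $j$ are exactly those members of $P$ that are active at step $j$ in the construction of $G$. There are five cases.

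1. If $j\in P$, nothing is added.
2. If $W'(j)$ is a rule, both evaluations apply that rule, and rules commute with restriction.
3. If $W'(j)=\lambda_{2b}$, both add a blank vertex.
4. If $j=p_b$ with $b\notin E$, the active set is $P_b$. By (1) and (E3), the rule $y_b$ creates exactly the facts of $G[(j+1)\cup P]$ that contain $j$.
5. If $W'(j)=\lambda_{2b+1}$ and $j>p_b$, both evaluations make $j$ a copy of $p_b$ over $c_b$ and their active vertices. For $b\in E$ this is the definition. For $b\notin E$ it follows by restricting (1), since the active set is contained in $P_b$.

This proves (2). As $\theta_{G[c_\ell]}$ is a restriction of $\theta_G$, we get $\chi(g\bar a)=\chi_\tau(u)$. By the choice of $W$, this depends only on $\tau$. ∎

In particular, $K$ has finite big Ramsey degrees.

### The big Ramsey structure

We finish with the recurrence argument of [9, Section 6], which extends [13]. It needs only Proposition 6.2.

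Refine $t$ so that $t(\bar a)$ also records the values of $t$ on all subtuples of $\bar a$, in every order. It still takes finitely many values on each $K^{(n)}$, determines quantifier-free types, and satisfies Proposition 6.2. For any self-embedding $\eta$ of $K$, the colouring $t\eta$ also satisfies that proposition: use $g\eta$ in place of $g$.

Call $s=t\eta$ *$n$-stable* if $sg$ and $s$ have the same range on $K^{(n)}$ for every self-embedding $g$. We claim that in this case, for every $g$ there is a self-embedding $h$ with
$$sgh=s\quad\text{on }K^{(n)}.\tag{3}$$
Apply Proposition 6.2, with $s$ in place of $t$, to the colouring $sg$. This gives $h_0$ and a map $\rho$ with $sgh_0=\rho\circ s$ on $K^{(n)}$. By stability, $\rho$ maps the finite range of $s$ onto itself. So it is a permutation, of some order $q$. Then $s(gh_0)^q=s$ on $K^{(n)}$, and $h=h_0(gh_0)^{q-1}$ satisfies (3).

We now construct self-embeddings $\eta_n$ such that $t\eta_n$ is $n$-stable and agrees with $t\eta_{n-1}$ on $K^{(n-1)}$. Start with $\eta_0=\mathrm{id}$. Given $\eta_{n-1}$, choose $g$ minimising the size of the range of $t\eta_{n-1}g$ on $K^{(n)}$. Choose $h$ by (3), applied to $t\eta_{n-1}$ on $K^{(n-1)}$, and put $\eta_n=\eta_{n-1}gh$. Minimality gives $n$-stability, and (3) gives agreement.

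Let $t^*$ equal $t\eta_n$ on $K^{(n)}$. Expand $K$ by one relation for each value of $t^*$. Two embeddings of a finite enumerated structure $A$ induce the same expansion exactly when they have the same $t^*$-value. By stability, all these finitely many values occur in every copy of $K$, so their number is at most the degree of $A$. By Proposition 6.2 for $t\eta_{|A|}$, their number is also at least the degree of $A$.

The expansion is therefore a big Ramsey structure. This proves Theorem 1.2, and with it Theorems 1.1 and 1.3. ∎
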